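\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Existence of quasiregular mappings]{Existence of quasiregular mappings between closed subRiemannian 3-manifolds}
\author{Claude}
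\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a map between closed co-oriented contact $3$-manifolds which is surjective on fundamental groups and has degree at least three is homotopic to a contact branched covering, and hence to a quasiregular mapping. Nothing is assumed about either contact structure. This is the contact version of a theorem of Edmonds, and it extends Giroux's theorem on branched coverings of the standard sphere to arbitrary targets. In dimension three it answers the existence question of Guo, Nicolussi Golo, Williams and Xuan for all homotopy classes of maps between such manifolds, except those of primitive degree one or two. As an application, we determine the closed $3$-manifolds that carry a contact structure admitting a quasiregular mapping from the Heisenberg group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

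Let $M$ and $N$ be connected equiregular subRiemannian manifolds of dimension three which are not Riemannian. Their horizontal bundles are then contact structures, their homogeneous dimension is $4$, and they are oriented by $\alpha\wedge d\alpha$, where $\alpha$ is any local contact form. A continuous, discrete, open and sense-preserving map $f\colon M\to N$ is called \emph{quasiregular} if its linear dilatation
\[
H_f(x)=\limsup_{r\to0}\frac{\sup\{d(f(x),f(y)):d(x,y)\le r\}}{\inf\{d(f(x),f(y)):d(x,y)=r\}}
\]
is finite everywhere and essentially bounded. Constant maps are thus excluded. When $M$ and $N$ are closed, the notion depends only on the two contact structures.

Quasiregular mappings entered subRiemannian geometry through the work of Heinonen and Holopainen \cite{HH} on Carnot groups. F\"assler, Lukyanenko and Peltonen \cite{FLP} studied them on manifolds and gave examples on the standard spheres and lens spaces. Guo, Nicolussi Golo, Williams and Xuan \cite{GNWX} proved their basic analytic properties on all equiregular manifolds. Examples have remained scarce, because such a map has to preserve the horizontal bundles almost everywhere. The following problem is posed in \cite[Section 3.6]{GNWX}.
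\medskip

\textbf{Problem:} \emph{Determine the pairs of subRiemannian manifolds $M$, $N$ that admit a non-trivial quasiregular mapping $M\to N$.}
\medskip

For closed Riemannian $3$-manifolds the basic existence result is due to Edmonds \cite{Ed}: a map of degree at least three between closed connected oriented $3$-manifolds which is surjective on fundamental groups is homotopic to a branched covering. On the contact side, Gonzalo \cite{Go} showed that a contact structure lifts to a covering branched along a transverse link. Giroux \cite{Gi02} proved that every closed co-oriented contact $3$-manifold arises in this way as a $3$-fold covering of the standard sphere $(\Sp^3,\xi_\st)$. Such coverings are studied further in \cite{Ca,CE,RV}; in \cite{CE,RV} the branch link in $(\Sp^3,\xi_\st)$ is fixed in advance. For a general target, the theorems of Edmonds and Gonzalo produce \emph{some} contact structure on $M$, but give no control over which one.

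Our main result is that both contact structures can be prescribed. The \emph{winding maps} in the statement are simple branched coverings which are local contactomorphisms off a transverse link, and are modelled along that link on the winding map of the Heisenberg group; see Definition \ref{def:winding}.

\begin{thmA}\label{thm:A}
Let $(M,\xi)$ and $(N,\eta)$ be closed connected co-oriented contact $3$-manifolds. Let $g\colon M\to N$ be a continuous map of degree $n\ge3$ which is surjective on fundamental groups. Then $g$ is homotopic to a winding map $p\colon(M,\xi)\to(N,\eta)$. For any subRiemannian metrics on $\xi$ and $\eta$, the map $p$ is quasiregular and has bounded length distortion.
\end{thmA}

In particular, $\xi$ may be Stein fillable while $\eta$ is overtwisted, and the Euler classes of $\xi$ and $\eta$ need not be related.

If $g$ has positive degree, then the index of $g_*\pi_1(M)$ in $\pi_1(N)$ is finite and divides $\deg g$. We call the quotient the \emph{primitive degree} of $g$. Quasiregular mappings between closed manifolds have positive degree, so part (1) below leaves only the primitive degrees one and two undecided.

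\begin{corollary}\label{cor:existence}
Let $M$ and $N$ be closed connected contact $3$-manifolds, with $M$ co-oriented.
\begin{enumerate}
\item If $N$ is co-oriented, every map $M\to N$ of primitive degree at least three is homotopic to a quasiregular mapping.
\item If $N$ is finitely covered by $\Sp^3$, there is a quasiregular mapping $M\to N$.
\item If $N$ is finitely covered by $\Sp^2\times\Sp^1$ and $b_1(M)>0$, there is a quasiregular mapping $M\to N$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rmk:sharp}
The bound $n\ge3$ in Theorem \ref{thm:A} cannot be lowered. There are maps $\mathbb T^3\to\Sp^3$ of every degree, but a discrete open one has degree at least three by the cup length estimate of Berstein and Edmonds \cite{BE78}.
\end{remark}

The proof of Theorem \ref{thm:A} proceeds cell by cell, as in the topological theory \cite{BE79,Ed}. We split $N$ into a neighborhood of a Legendrian graph, some convex discs, and a tight ball. The preimage of the graph can be made Legendrian, but its contact framing may be too negative, and in a tight manifold this cannot in general be repaired by an isotopy. We tie small trefoils into the preimage instead. This raises the framing and does not change the homotopy class of the map. The device goes back to Rudolph's construction of quasipositive surfaces with a given Seifert form \cite{Ru}. Next, we add tubes to the preimages of the discs until their dividing sets are those of branched coverings. All the remaining complexity of $(M,\xi)$ now lies over the ball, where we absorb it by a relative version of Giroux's theorem.

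As an application, we consider maps from the first Heisenberg group $\He$. A contact $3$-manifold $N$ is \emph{Heisenberg elliptic} if there is a quasiregular mapping $\He\to N$. F\"assler, Lukyanenko and Tyson \cite{FLT} asked which manifolds have this property, and proved that $\pi_1(N)$ must have growth of order at most four. The closed $3$-manifolds admitting a quasiregular mapping from $\R^3$ are the quotients of $\Sp^3$, $\Sp^2\times\Sp^1$ and $\mathbb T^3$, by Jormakka's theorem \cite{Jo} and geometrization. We obtain the subRiemannian counterpart. A \emph{nilmanifold} will mean a quotient $\Gamma\backslash\He$ by a lattice, oriented by the contact structure it inherits from $\He$.

\begin{thmA}\label{thm:B}
Let $(N,\eta)$ be a closed connected contact $3$-manifold.
\begin{enumerate}
\item If $N$ is finitely covered by $\Sp^3$ or $\Sp^2\times\Sp^1$, then $(N,\eta)$ is Heisenberg elliptic, whatever $\eta$ is.
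\item If $(N,\eta)$ is Heisenberg elliptic and $N$ is not as in (1), then $N$ has an orientation-preserving finite covering by a nilmanifold.
\end{enumerate}
Consequently, a closed orientable $3$-manifold carries a Heisenberg elliptic contact structure if and only if it has one of the geometries $\Sp^3$, $\Sp^2\times\R$ and $\mathrm{Nil}$.
\end{thmA}

Section \ref{sec:prelim} collects the tools from surface theory and contact topology. Section \ref{sec:ball} solves the extension problem over a ball, and Section \ref{sec:proof} proves Theorem \ref{thm:A}. Section \ref{sec:elliptic} proves Theorem \ref{thm:B} and lists what remains open.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:proof}, contact structures are co-oriented and contact maps preserve co-orientations, unless stated otherwise. We refer to \cite{Ge} for the standard terminology, for Gray's theorem, and for the fact that an isotopy of contact embeddings of a compact domain extends to an ambient contact isotopy.

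\subsection{Winding maps}

Let $\varpi(r,\theta)=(r/\sqrt2,2\theta)$ in polar coordinates on $\R^2$. Then $\varpi^*(r^2d\theta)=r^2d\theta$, so $\varpi\times\id$ preserves the contact form $dz+r^2d\theta$ on $\R^2\times\R$. This is the winding map of \cite{HH}.

\begin{definition}\label{def:winding}
A continuous map $p$ between contact $3$-manifolds is a \emph{winding map} if near each point it is either a local contactomorphism, or equal to $\varpi\times\id$ in charts in which both contact structures are $\ker(dz+r^2d\theta)$. We also require that each fiber contains at most one branch point. The charts are called \emph{winding charts}.
\end{definition}

The branch values of a proper winding map form a properly embedded transverse $1$-manifold. The local model differs from the one in \cite{Go,Gi02} only in its radial profile.

\begin{lemma}\label{lem:qr}
A winding map $p$ between closed contact $3$-manifolds has bounded length distortion and is quasiregular, for any subRiemannian metrics.
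\end{lemma}

\begin{proof}
Give the model the metric lifted from $\R^2$. The map $\varpi$ multiplies the length of a plane curve by a factor in $[1/\sqrt2,\sqrt2]$. Hence $\varpi\times\id$ sends horizontal curves to horizontal curves with the same bounds, and horizontal curves have horizontal lifts. By compactness, $p$ distorts lengths by at most a constant factor $C$. Projecting and lifting geodesics, we get $C^{-1}d(x,y)\le d(p(x),p(y))\le Cd(x,y)$ for each $x$ and all $y$ near $x$. Thus $H_p\le C^2$ everywhere. The topological requirements are clear from the model.
\end{proof}

\subsection{Branched coverings of surfaces}

Surfaces are compact and oriented. A \emph{simple covering} is an orientation-preserving branched covering which is unbranched near the boundary, is modelled on $\varpi$ at its branch points, and has at most one branch point in each fiber. The charts at the branch values can be prescribed, after composing with a homeomorphism supported near the branch points. We use three classical facts.

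\begin{enumerate}
\item[(S1)] Let $F$ be connected and $n\ge2$. Every orientation-preserving $n$-fold covering $\partial F\to\partial D^2$ extends to a simple covering $F\to D^2$. If $\partial F=\partial_0\sqcup\partial_1$ with $\partial_1$ a circle, then every orientation-preserving $n$-fold covering of one boundary circle of an annulus by $\partial_0$ extends to a simple covering of the annulus by $F$.
\item[(S2)] Suppose two connected simple coverings of $D^2$ have the same number of branch points and are identified over $\partial D^2$. Then the identification extends to an isomorphism of coverings over a diffeomorphism of $D^2$ which is the identity near $\partial D^2$.
\item[(S3)] Let $P\to D^2$ be a simple covering of degree $n\ge3$ with $\partial P$ connected. Every diffeomorphism of $P$ which is the identity near $\partial P$ is isotopic, relative to $\partial P$, to a lift of a diffeomorphism of $D^2$ which is the identity near $\partial D^2$.
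\end{enumerate}

Fact (S1) is proved by writing down a list of transpositions; each pair of equal transpositions adds one to the genus. Fact (S2) says that the braid group acts transitively on the tuples of transpositions of given length and product that generate the symmetric group. See \cite{BE79,Kl,MP} for both. For $n=3$, fact (S3) is the lifting theorem of Hilden, in the form given in \cite{MM}; see also \cite{Hi}. The general case follows from this one. Indeed, by (S2) there is a subdisc whose preimage consists of $n-3$ discs and a $3$-fold covering $P_3$ such that $P\setminus\Int P_3$ is an annulus. A diffeomorphism supported in the subdisc lifts on the extra discs to maps isotopic to the identity.

In (S2) and (S3) the diffeomorphism of $D^2$ can be taken to be the identity in given oriented charts at the branch values. Its lift is then smooth.

\subsection{Convex surfaces}

A surface $F$, closed or with Legendrian boundary, is \emph{convex} if it is transverse to a contact vector field. The flow of the field identifies a neighborhood of $F$ with a neighborhood of $F\times\{0\}$ in $F\times\R$, carrying an $\R$-invariant contact form $\beta+u\,dt$. The contact condition reads
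\begin{equation}\label{eq:convex}
u\,d\beta+\beta\wedge du>0 .
\end{equation}
Conversely, if $\beta$ is the restriction of a contact form to $F$, then any contact Hamiltonian whose restriction $u$ to $F$ satisfies \eqref{eq:convex} generates a field transverse to $F$. The \emph{dividing set} is $\{u=0\}$, and we write $F_\pm=\{\pm u\ge0\}$. We need the following results.

\begin{enumerate}
\item[(C1)] A closed surface becomes convex after a small perturbation, which can be supported away from given nondegenerate elliptic points. For a closed convex surface, the Euler class of the contact structure takes the value $\chi(F_+)-\chi(F_-)$ on $F$. A convex sphere in a tight manifold has connected dividing set \cite{Gi91}.
\item[(C2)] A \emph{standard collar} of a Legendrian boundary circle is an annulus $\R/\Z\times[0,1]\times\{0\}$ near which the contact form is $\sin(2\pi mx)\,dy+\cos(2\pi mx)\,dt$, where $m\ge1$. It is foliated by the Legendrian circles $y=\mathrm{const}$. A surface with standard collars can be perturbed away from the collars so that the field $\partial_t$ extends to a transverse contact field \cite[Proposition 3.1]{Ho}.
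\item[(C3)] Let $c$ be a Legendrian arc which meets a convex surface $F$ only at its ends. Suppose that the ends lie on the dividing set and that at both ends $c$ leaves $F$ along the contact field. Then the surface obtained by attaching a suitable thin tube along $c$ is convex. Each of $F_\pm$ gains a $1$-handle, and the dividing set changes by an oriented band sum. This is the attachment of a contact $1$-handle \cite{Gi91,Oz}.
\end{enumerate}

The first and last parts of the next lemma are forms of Giroux's flexibility theorem. We give the proofs since we need the relative statements.

\begin{lemma}\label{lem:invariant}
All contact structures below are positive and $\R$-invariant.
\begin{enumerate}
\item Suppose that two contact structures on $F\times\R$ define the same sets $F_\pm$ and agree over an open set $A\supset\partial F$. Then an equivariant isotopy, fixed over $A$, carries one to the other.
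\item Let $F\times\R$ and $\Sigma\times\R$ carry contact structures, and let $h\colon F\to\Sigma$ be a simple covering with $h^{-1}(\Sigma_\pm)=F_\pm$ and with no branch value on the dividing set. Suppose that $h\times\id$ is contact near $\partial F\times\R$. Then there is an equivariant winding map $F\times\R\to\Sigma\times\R$ which equals $h\times\id$ near $\partial F\times\R$.
\item If $\partial F$ is Legendrian and $\varepsilon>0$, there is a contactomorphism $F\times\R\to F\times(-\varepsilon,\varepsilon)$ which is the identity near $F\times\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the forms be $\beta_i+u_i\,dt$, $i=0,1$. By \eqref{eq:convex}, zero is a regular value of each $u_i$, so $u_0/u_1$ is smooth and positive. After multiplying the second form by this function we have $u_0=u_1$, and the forms agree over $A$. Since \eqref{eq:convex} is linear in $\beta$, the segment between the forms consists of contact forms. The vector field in Gray's theorem is invariant and vanishes over $A$.

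(2) Near a branch value, rescale the form on $\Sigma\times\R$ to $\pm dt+\beta$. Then $d\beta$ is an area form, so $\beta=r^2d\theta+dk$ in a suitable chart. A shear in the $t$-direction, supported near this value, removes the term $dk$. Arrange that $h=\varpi$ in these charts. The pull-back of the form under $h\times\id$ is now a smooth invariant contact form, for which $h\times\id$ is a winding map. By (1) it is equivalent to the given structure on $F\times\R$.

(3) Let $\rho\ge0$ be smooth, equal to $1$ near $0$, and positive exactly on $(-\varepsilon,\varepsilon)$. Put $\alpha=\beta+u\,dt$. The contact field with Hamiltonian $\rho(t)u$ is $\rho\,\partial_t+Y$, where $Y\in\ker\alpha$ and $\iota_Yd\alpha=-u\rho'\,dt$ on $\ker\alpha$. Hence $dt(Y)=0$, and $Y=0$ wherever $\ker\alpha=TF$. It follows that $Y$ is tangent to the Legendrian curves $\partial F\times\{t\}$. The flow $\phi_s$ of the field is therefore complete, and $(x,s)\mapsto\phi_s(x,0)$ is the required map.
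\end{proof}

\subsection{Liouville surfaces and open books}

A \emph{Liouville form} on a surface $R$ is a $1$-form $\beta$ with $d\beta>0$ which is positive on the oriented boundary. These forms make up a convex set. The field $Z$ with $\iota_Zd\beta=\beta$ points outwards along $\partial R$. We write
\[
R_\beta=\big(R\times[-1,1],\ \ker(dt+\beta)\big).
\]
The field $V=t\partial_t+Z$ is contact. For $s\ge0$ we denote by $\Delta_s\colon R_\beta\to R_\beta$ its flow for time $-s$.

An embedding $j$ of $R$ into a contact manifold is \emph{Liouville} if $j^*\alpha$ is a Liouville form for some contact form $\alpha$. An isotopy through such embeddings is a \emph{Liouville isotopy}. The main examples are the ribbons of Legendrian graphs. The following lemma is a variant of the neighborhood theorem in \cite{Av}.

\begin{lemma}\label{lem:liouville}
Let $Y$ be a closed contact $3$-manifold and $\beta$ a Liouville form on $R$.
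\begin{enumerate}
\item Every Liouville embedding $j\colon R\to Y$ is Liouville isotopic to $J|_{R\times\{0\}}$ for some contact embedding $J\colon R_\beta\to Y$.
\item If the restrictions to $R\times\{0\}$ of two contact embeddings $J_0,J_1\colon R_\beta\to Y$ are Liouville isotopic, then $J_1=\Phi\circ J_0$ for a contactomorphism $\Phi$ of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta'=j^*\alpha$ be a Liouville form and put $\beta_\tau=(1-\tau)\beta+\tau\beta'$. Define $X_\tau$ by
\[
\iota_{X_\tau}d\beta_\tau=\beta-\beta'-C\beta_\tau .
\]
For large $C$ this field points inwards along $\partial R$, so it has a flow $\phi_\tau\colon R\to R$, $0\le\tau\le1$. Cartan's formula gives
\[
\phi_1^*\beta'=e^{-C}\beta+dk,\qquad k=\int_0^1e^{-C(1-\tau)}\,\beta_\tau(X_\tau)\circ\phi_\tau\,d\tau .
\]
The function $\beta_\tau(X_\tau)$ does not depend on $C$, so $k=O(1/C)$. Thus, for large $C$, the map $(x,t)\mapsto(\phi_1(x),e^{-C}t-k(x))$ is a contact embedding of $R_\beta$ into $(R\times(-\varepsilon,\varepsilon),dt+\beta')$. For small $\varepsilon$ the Reeb flow of $\alpha$ embeds the latter manifold in $Y$. Call the composition $J(j,\alpha,\beta)$. It depends smoothly on the data, and one value of $C$ serves for a compact family. If $\beta'=\beta$, it is $\Delta_C$ followed by the Reeb embedding.

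For (1), the embeddings $J(j,\alpha,\beta_\tau)|_{R\times\{0\}}$ form a Liouville isotopy. For $\tau=1$ we get $j$ composed with the backward Liouville flow, which is Liouville isotopic to $j$.

For (2), let $j_\sigma$ be the isotopy. By convexity we can choose contact forms $\alpha_\sigma$, smooth in $\sigma$, such that $j_\sigma^*\alpha_\sigma$ is Liouville and $J_i^*\alpha_i=dt+\beta$. Then $J(j_\sigma,\alpha_\sigma,\beta)$ is a contact isotopy from $J_0\circ\Delta_C$ to $J_1\circ\Delta_C$. Hence $J_0$ and $J_1$ are contact isotopic.
\end{proof}

If $R$ is a disc and $Y$ is connected, the hypothesis of (2) always holds. This follows from (1) with $\beta=r^2d\theta$ and the contact disc theorem \cite[Section 2.6]{Ge}.

A contact form is \emph{adapted} to an open book if it is positive on the binding and its differential is positive on the pages. The open book then \emph{supports} the contact structure. We use three facts from Giroux's theory \cite{Gi02}; see \cite{Et} for an exposition. Let $Y$ be a closed connected contact $3$-manifold.

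\begin{enumerate}
\item[(O1)] A Liouville embedding of a connected surface into $Y$ is Liouville isotopic to an embedding into the interior of a page of a supporting open book with connected binding, which is Liouville for an adapted form.
\item[(O2)] Two positive contact forms adapted to the same open book are joined by a path of contact forms whose restrictions to the pages are convex combinations of the two given restrictions.
\item[(O3)] There are a contact embedding $S_\beta\subset Y$ and a Heegaard splitting $Y=N_0\cup N_1$ of genus $k\ge1$ with $N_0\subset\Int S_\beta$ and with the following property. The handlebody $N_1$ is tight and is cut into a ball by disjoint convex discs $D_1,\dots,D_k$. Each $D_i$ has Legendrian boundary, a standard collar, and a dividing set consisting of one arc.
\end{enumerate}

For (O1), note that by Lemma \ref{lem:liouville}(1) we may take the surface to be the ribbon of a Legendrian graph. Such a ribbon lies in a page, by Giroux's construction from a contact cell decomposition or by its relative version \cite{HKM}; the statement appears in this form in \cite{BO}. Positive stabilizations, which take place away from a given compact part of one page, make the binding connected. The path in (O2) is the one used to prove that an open book determines the contact structure up to isotopy: one adds to both forms a large multiple of a form vanishing on the pages, and then interpolates linearly. Finally, (O3) is the contact Heegaard splitting of an open book with page $S$. The discs $D_i$ are product discs, whose Legendrian boundaries have Thurston--Bennequin invariant $-1$.

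\section{Extension over a tight ball}\label{sec:ball}

We say that a surface is \emph{level} for a winding map if, near each branch value that it contains, it is a plane $\{z=\mathrm{const}\}$ in a winding chart. The preimage of a level surface is smooth. This section proves the following contact version of the extension theorem of Berstein and Edmonds \cite{BE79}.

\begin{theorem}\label{thm:extension}
Let $B$ be a tight ball with convex boundary $\Sigma$, and let $W$ be a compact connected domain with smooth boundary, each in a contact $3$-manifold. Let $p_0$ be a proper winding map of degree $n\ge3$ from a neighborhood of $\partial W$ onto a neighborhood of $\Sigma$. Assume that $p_0^{-1}(\Sigma)=\partial W$ and that the inner side of $\partial W$ is mapped to the inner side of $\Sigma$. Assume also that $\Sigma$ is level and that $p_0^{-1}(\Sigma_+)$ and $p_0^{-1}(\Sigma_-)$ are connected. Then there is a winding map $W\to B$ of degree $n$ which agrees with $p_0$ near $\partial W$.
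\end{theorem}

\subsection{Coverings of the sphere with a prescribed piece}

\begin{proposition}\label{prop:sphere}
Let $h\colon R\to D$ be a connected simple covering of a disc, of degree $n\ge3$. Let $\beta$ be a Liouville form on $D$ which equals $r^2d\theta$ in the charts at the branch values, so that $\tilde\beta=h^*\beta$ is a smooth Liouville form on $R$. Let $Y$ be a closed connected contact $3$-manifold, and let
\[
J\colon R_{\tilde\beta}\to Y,\qquad I\colon D_\beta\to(\Sp^3,\xi_\st)
\]
be contact embeddings. Then there is a winding map $q\colon Y\to(\Sp^3,\xi_\st)$ of degree $n$ with $q\circ J=I\circ(h\times\id)$ and $q^{-1}(I(D_\beta))=J(R_{\tilde\beta})$.
\end{proposition}

\begin{proof}
We follow Giroux's argument for the absolute case and keep track of $R$. By (O1), after a Liouville isotopy the surface $J(R\times\{0\})$ lies in the interior of a page $P$ with connected boundary. We denote this subsurface of $P$ by $R$ again, and let $\alpha$ be the adapted form. Each component $T$ of $P\setminus\Int R$ meets $\partial P$. Otherwise $\partial T$ would consist of circles of $\partial R$ with reversed orientation, and $0<\int_Td\alpha=\int_{\partial T}\alpha<0$. Hence $P\setminus\Int R$ is connected.

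By (S1), $h$ extends to a simple covering $h\colon P\to D'$ of a larger disc, with $h^{-1}(D)=R$. Extend $\beta$ to a Liouville form on $D'$. After adding an exact form supported near the new branch values, we have $\beta=r^2d\theta$ in charts at all branch values. By (S3), the monodromy of the open book is represented by a lift $\tilde b$ of a diffeomorphism $b$ of $D'$. We take $b$ to be the identity near $\partial D'$ and in the charts. In particular $b^*\beta=\beta$ there.

Let $\rho\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For large $K$, the form
\[
K\,ds+(1-\rho(s))\beta+\rho(s)\,b^*\beta
\]
is a contact form on the mapping torus $D'\times[0,1]/(x,1)\sim(b(x),0)$. It extends in the usual way over a solid torus, to an adapted form on an open book with page $D'$. This contact manifold is $(\Sp^3,\xi_\st)$.

The map $h\times\id$ sends the mapping torus of $\tilde b$ onto that of $b$. We extend it over the solid tori as the unbranched $n$-fold covering. This gives a map $q'\colon Y'\to\Sp^3$, where $Y'$ is the open book with page $P$ and monodromy $\tilde b$. Near the branch values the form on $\Sp^3$ is $K\,ds+r^2d\theta$. So its pull-back is a smooth contact form $\alpha'$ adapted to $Y'$, and $q'$ is a winding map. For large $K$, the coordinate $t=Ks$ near the page $s=0$ defines contact embeddings $J'\colon R_{\tilde\beta}\to Y'$ and $I'\colon D_\beta\to\Sp^3$. The conclusion of the proposition holds for $q'$, $J'$ and $I'$.

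Identify $Y$ with $Y'$ by a diffeomorphism of open books which is the identity on $P$. By (O2), $\alpha$ and $\alpha'$ are joined by contact forms that all restrict to Liouville forms on $R$. Gray's theorem then gives a contactomorphism $\Phi\colon Y\to Y'$ such that the restrictions of $\Phi\circ J$ and $J'$ to $R\times\{0\}$ are Liouville isotopic. By Lemma \ref{lem:liouville}(2) we may assume that $\Phi\circ J=J'$. Since $D$ is a disc, there is also a contactomorphism $\Phi'$ of $\Sp^3$ with $\Phi'\circ I'=I$. Put $q=\Phi'\circ q'\circ\Phi$.
\end{proof}

\subsection{Capping off}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
We close up $W$ and $B$ by caps to which Proposition \ref{prop:sphere} applies.

\emph{Step 1: normalization of the contact field.} Let $v$ be the contact field transverse to $\Sigma$. Reversing it only interchanges $\Sigma_+$ and $\Sigma_-$, so we let it point into $B$. Consider a branch value on $\Sigma$. In the winding chart the contact form restricts to $r^2d\theta$ on $\Sigma$, and \eqref{eq:convex} says that $2u-r\partial_ru$ has a fixed strict sign. In particular $u(0)\ne0$. Cutting off $u-u(0)$ at radius $\varepsilon$ changes $u$ and $r\partial_ru$ by $O(\varepsilon)$. So we may assume that $u$ is constant near the branch value, without changing $\Sigma_\pm$. After a translation in $z$ and a dilation of the chart, and with a suitable extension of the Hamiltonian off $\Sigma$, we get
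\begin{equation}\label{eq:normal}
\Sigma=\{z=\pm1\},\qquad v=z\partial_z+\tfrac12r\partial_r
\end{equation}
near each branch value in $\Sigma_\pm$. This field commutes with $\varpi\times\id$. Hence $v$ lifts to a smooth contact field, and $\partial W$ is convex with $(\partial W)_\pm=p_0^{-1}(\Sigma_\pm)$.

By (C1), $\Sigma_\pm$ are discs. The Euler class vanishes on the boundary $\partial W$, so $\chi((\partial W)_+)=\chi((\partial W)_-)$. By the Riemann--Hurwitz formula, $\Sigma_+$ and $\Sigma_-$ contain the same number $m$ of branch values.

\emph{Step 2: the caps.} Choose a Liouville form $\beta$ on a disc $D$ which equals $r^2d\theta$ in charts at $m$ marked points. Let $\hat D$ be the completion of $D$ along the Liouville field. Let $C_0\subset\hat D\times\R$ be $D\times[-1,1]$, rounded so that its boundary is transverse to $V=t\partial_t+Z$ and each half $\partial C_0\cap\{\pm t\ge0\}$ projects homeomorphically onto $D$. We keep it flat near the marked points. The two halves are $(\partial C_0)_\pm$, and near the marked points the pair $(\partial C_0,V)$ has the form \eqref{eq:normal} with $z=t$.

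Choose an orientation-preserving diffeomorphism $\psi\colon\Sigma\to\partial C_0$ which maps $\Sigma_\pm$ to $(\partial C_0)_\pm$, takes branch values to marked points, and is the identity in the charts. The covering over $\Sigma_+$ then defines a connected simple covering $h\colon R\to D$. Let $\tilde C_0$ be the preimage of $C_0$ under $h\times\id$. The coverings $\partial W\to\Sigma$ and $\partial\tilde C_0\to\partial C_0$ are isomorphic over the upper half. By (S2) we can change $\psi$ on the lower half so that it lifts to a diffeomorphism $\partial W\to\partial\tilde C_0$.

The fields $v$ and $V$ define invariant contact structures on $\Sigma\times\R$ and $\partial C_0\times\R$. By \eqref{eq:normal}, $\psi\times\id$ is contact near the lines of branch values. By Lemma \ref{lem:invariant}(1), it is equivariantly isotopic to a contactomorphism $\Psi$, through an isotopy fixed near these lines. The isotopy lifts. So $\Psi$ is covered by a contactomorphism $\tilde\Psi\colon\partial W\times\R\to\partial\tilde C_0\times\R$.

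The flow of $V$ embeds $\partial C_0\times\R$ in $\hat D\times\R$. The sphere $\Psi(\Sigma\times\{0\})$ is transverse to $V$ and bounds a ball $C$. After composing $\Psi$ with the backward flow, we have $C\subset\Int D_\beta$. Let $\tilde C\subset R_{\tilde\beta}$ be the preimage of $C$. Since $v$ points into $B$ and $V$ points out of $C$, we can form the closed contact manifolds
\[
Y_0=B\cup_\Psi C,\qquad Y=W\cup_{\tilde\Psi}\tilde C .
\]
Near $\partial W$ the maps $p_0$ and $h\times\id$ coincide.

\emph{Step 3: conclusion.} The ball $C$ embeds in $(\Sp^3,\xi_\st)$ by Lemma \ref{lem:liouville}(1). Its complement there is a tight ball with the same boundary germ as $B$. By Eliashberg's uniqueness theorem for tight balls \cite{El}, $Y_0$ is contactomorphic to $(\Sp^3,\xi_\st)$.

The maps $\Delta_s$, $s\ge0$, send $\tilde C$ into itself, and for large $s$ they send all of $R_{\tilde\beta}$ into $\tilde C$. Fix such an $s$. By isotopy extension there is a contactomorphism $\Phi$ of $Y$ which equals $\Delta_s$ near $\tilde C$. Then $J=\Phi^{-1}\circ\Delta_s$ is a contact embedding $R_{\tilde\beta}\to Y$ which is the inclusion near $\tilde C$. In the same way we get a contact embedding $I\colon D_\beta\to Y_0$ which is the inclusion near $C$. Proposition \ref{prop:sphere} gives a winding map $q\colon Y\to Y_0$ of degree $n$, equal to $h\times\id$ near $\tilde C$, with $q^{-1}(C)=\tilde C$. Its restriction to $W$ is the required map.
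\end{proof}

\section{Deformation of maps to winding maps}\label{sec:proof}

In this section we prove Theorem \ref{thm:A} and Corollary \ref{cor:existence}. Let $g\colon(M,\xi)\to(N,\eta)$ be as in the theorem. Apply (O3) to $N$, and fix $S_\beta$, $N_0$, $N_1$ and $D_1,\dots,D_k$ as given there.

\subsection{The handlebody}

\begin{lemma}\label{lem:handlebody}
After a homotopy, $g$ is an $n$-fold covering and a local contactomorphism over $\Int S_\beta$.
\end{lemma}

\begin{proof}
By Edmonds' theorem \cite{Ed} we may assume that $g$ is a branched covering. Its branch values form a graph, and $S_\beta$ is a regular neighborhood of a graph. After an isotopy the two are disjoint, and we may take $g$ to be smooth over $S_\beta$. Then there are an $n$-fold covering $\pi\colon\tilde S\to S$, possibly disconnected, and an orientation-preserving embedding $\iota\colon\tilde S\times[-1,1]\to M$ such that
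\begin{equation}\label{eq:cover}
g^{-1}(S_\beta)=\iota(\tilde S\times[-1,1]),\qquad g\circ\iota=\pi\times\id .
\end{equation}

We can change $\iota$ in two ways while keeping \eqref{eq:cover} and the homotopy class of $g$. The first is an isotopy. The second is to tie a knot in a band of $\tilde S$. More precisely, let $B'$ be a ball which meets the image of $\iota$ in an unknotted $1$-handle. Replace this handle by a knotted one with the same Seifert framing, and call the new embedding $\iota'$. Define $\kappa\colon M\to M$ to be the identity outside $B'$ and $\iota\circ(\iota')^{-1}$ on the new handle. The rest of $B'$ is a knot exterior, which has to be mapped to the solid torus complementary to the old handle. By the choice of framing, the boundary map takes the boundary of a Seifert surface to the boundary of a meridian disc. So $\kappa$ extends over the Seifert surface, and then over its complement, with interior points going to interior points. As $\kappa$ maps $B'$ to itself and is the identity elsewhere, it is homotopic to the identity. The pair $g\circ\kappa$, $\iota'$ satisfies \eqref{eq:cover}.

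Now isotope $\iota$ so that a spine of $\tilde S=\tilde S\times\{0\}$ is a Legendrian graph and $T\tilde S=\xi$ as oriented planes at its vertices. Along each edge $e$, the plane $\xi$ makes an integer number $k_e$ of full turns relative to $T\tilde S$. A Legendrian stabilization of $e$ lowers $k_e$ by $1$. A connected sum with a small Legendrian right-handed trefoil of Thurston--Bennequin invariant $1$ raises $k_e$ by $2$, because $\mathrm{tb}(K\#K')=\mathrm{tb}(K)+\mathrm{tb}(K')+1$. Both operations are allowed, so we can arrange that $k_e=0$ for all $e$.

The surface $\tilde S$ is then isotopic to a ribbon of its spine, hence to a Liouville embedding. By Lemma \ref{lem:liouville}(1) and the uniqueness of tubular neighborhoods, $\iota$ is isotopic to a contact embedding of $\tilde S_{\pi^*\beta}$. The lemma follows from \eqref{eq:cover}.
\end{proof}

From now on $g$ is as in Lemma \ref{lem:handlebody}, and $M_i=g^{-1}(N_i)$ for $i=0,1$. Since $M_0$ covers $N_0$, it is a disjoint union of handlebodies. Hence $M_1$ is connected.

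\begin{lemma}\label{lem:onto}
The map $g\colon M_1\to N_1$ is surjective on fundamental groups.
\end{lemma}

\begin{proof}
Let $N_1'\to N_1$ be the covering that corresponds to $g_*\pi_1(M_1)$. The lift $M_1\to N_1'$ preserves boundaries and has non-zero degree. So $N_1'$ is compact and $\partial M_1$ maps onto $\partial N_1'$. Let $\gamma$ be a loop in $\partial N_0$ which is contractible in $N_0$. Each lift of $\gamma$ to $\partial N_1'$ is the image of a lift to $\partial M_0$, and is therefore closed. Thus $N_1'\to N_1$ extends to a connected covering $N'\to N$. The lift of $g$ extends over $M_0$, because the boundary of a handlebody carries its fundamental group. Since $g_*\pi_1(M)=\pi_1(N)$, the covering has one sheet.
\end{proof}

\subsection{The discs}

A system of $k$ disjoint co-oriented properly embedded surfaces in a $3$-manifold defines a \emph{collapse map} to a wedge $\Theta$ of $k$ circles. It wraps a bicollar of the $i$-th surface around the $i$-th circle and sends everything else to the vertex. The collapse map $c\colon N_1\to\Theta$ of $(D_1,\dots,D_k)$ is a homotopy equivalence.

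Call a system $(F_1,\dots,F_k)$ in $M_1$ \emph{admissible} if $F_i=g^{-1}(D_i)$ near $\partial M_1$ and its collapse map is homotopic to $c\circ g$ relative to $\partial M_1$. Such systems exist by transversality. Admissibility is preserved by isotopies supported in the interior. It is also preserved when we attach a tube to $F_i$ along an arc which leaves $F_i$ on the same side at both ends and is otherwise disjoint from the system. Indeed, the trace of this surgery is a cobordism of systems in $M_1\times[0,1]$.

\begin{lemma}\label{lem:discs}
There is an admissible system such that each $F_i$ has the following properties.
\begin{enumerate}
\item It is convex, for a contact field which near $\partial F_i$ is the lift of the contact field of $D_i$.
\item Its dividing set consists of $n$ arcs.
\item The surfaces $(F_i)_+$ and $(F_i)_-$ are connected.
\end{enumerate}
\end{lemma}

\begin{proof}
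We first make the surfaces connected by Stallings' folding argument \cite{St}. Take an admissible system with the least total number of components. Its dual graph $G$ has a vertex for each component of $M_1\setminus\bigcup F_i$ and an oriented edge labelled $i$ for each component of $F_i$. The collapse map factors through the labelling map $G\to\Theta$. By Lemma \ref{lem:onto}, the latter is surjective on fundamental groups.

If two distinct edges with the same label started at the same vertex, or ended at the same vertex, we could join the two components by a tube. This contradicts minimality, so $G\to\Theta$ is an immersion. An immersion maps reduced edge paths to reduced edge paths. Hence each circle of $\Theta$ lifts to a loop with one edge at the base vertex. As $G$ is connected, it follows that $G=\Theta$. Thus each $F_i$ is connected, and so is $M_1\setminus\bigcup F_i$. Both properties persist when further tubes are attached.

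Since $g$ is a contact covering near $\partial M_1$, a thin standard collar of $\partial D_i$ lifts to standard collars of $\partial F_i$. So (C2) gives (1). The dividing set of $F_i$ has $2n$ end points, and therefore consists of $n$ arcs and some circles.

Any two components of the dividing set can be joined by an arc in $M_1\setminus\bigcup F_j$ which leaves $F_i$ on the positive side at both ends. We take it to be Legendrian and apply (C3). Joining a circle to an arc removes the circle. Repeating this gives (2). Now every component of $(F_i)_\pm$ is adjacent to a dividing arc. If $(F_i)_+$ has two components, choose an arc adjacent to each and join these two arcs. Their band sum again consists of two arcs. The number of components of $(F_i)_+$ drops, and that of $(F_i)_-$ does not increase. Treating $(F_i)_-$ in the same way, we obtain (3).
\end{proof}

Put $X=N_0\cup D_1\cup\dots\cup D_k$.

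\begin{lemma}\label{lem:skeleton}
There are open sets $U\supset X$ and $\tilde U\supset M_0$ and a proper winding map $p_0\colon\tilde U\to U$ of degree $n$ such that:
\begin{enumerate}
\item $p_0=g$ near $M_0=p_0^{-1}(N_0)$;
\item the surfaces $p_0^{-1}(D_i)$, with the bicollars pulled back from those of $D_i$, form an admissible system;
\item every neighborhood of $X$ contains a disc in $U\setminus X$ with connected preimage.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the system from Lemma \ref{lem:discs} and fix $i$. Remove from $D_i$ a thin outer part of its standard collar, bounded by a Legendrian circle, and remove its lift from $F_i$. Call the remaining surfaces $D$ and $F$. They have invariant neighborhoods $D\times(-\varepsilon,\varepsilon)\subset\Int N_1$ and $F\times(-\varepsilon,\varepsilon)\subset\Int M_1$, which we take disjoint for different $i$. Near $\partial F\times(-\varepsilon,\varepsilon)$, the map $g$ is the product of a covering of collars with the identity.

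Orient the dividing arcs as the boundaries of the positive regions. Each of the $n$ dividing arcs of $F$ then runs from a preimage of the initial point of the dividing arc of $D$ to a preimage of its terminal point. So the covering of collars extends over neighborhoods of the arcs, mapping each arc diffeomorphically onto that of $D$. This defines $n$-fold coverings $\partial F_\pm\to\partial D_\pm$. As $F_\pm$ are connected and $D_\pm$ are discs, (S1) extends the map to a simple covering $h\colon F\to D$ with $h^{-1}(D_\pm)=F_\pm$.

Let $P\colon F\times\R\to D\times\R$ be the winding map from Lemma \ref{lem:invariant}(2), and let $e\colon F\times\R\to F\times(-\varepsilon,\varepsilon)$ be the contactomorphism from Lemma \ref{lem:invariant}(3). By equivariance, $P^{-1}(D\times\{0\})$ is the graph of a continuous function on $F$ that vanishes near $\partial F$, and the sets $P^{-1}(D\times\{t\})$ are its translates. The image of this graph under $e$ is therefore a bicollared surface, topologically isotopic to $F$ relative to a neighborhood of the boundary. For small $\delta$ define
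\[
p_0=P\circ e^{-1}\quad\text{on}\quad e\big(P^{-1}(D\times(-\delta,\delta))\big).
\]
This map equals $g$ near $\partial F$. Do this for each $i$, and put $p_0=g$ near $M_0$ and near the collars that were removed. Restricting to the preimage of a small neighborhood $U$ of $X$, we get (1) and (2). The discs in (3) are $D\times\{t\}$ for small $t>0$.
\end{proof}

\subsection{The ball}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $p_0$ be as in Lemma \ref{lem:skeleton}, and let $L\subset U$ be its set of branch values. The set $E=N\setminus X$ is a tight open $3$-ball. Choose a smooth closed ball $B\subset E$ with $N\setminus\Int B\subset U$. Make $\Sigma=\partial B$ transverse to $L$, and then level by small local isotopies. The points of $\Sigma\cap L$ are now nondegenerate elliptic points. By (C1) we may assume that $\Sigma$ is also convex, with a single dividing circle.

We claim that $B$ can be enlarged so that $p_0^{-1}(\Sigma_\pm)$ are connected. The shell $\Omega=E\setminus B$ is connected and simply connected. Since $p_0$ is proper and open, every component of $p_0^{-1}(\Omega)$ maps onto $\Omega$. By Lemma \ref{lem:skeleton}(3), $p_0^{-1}(\Omega)$ is therefore connected. Fix a base point $y$ on the dividing circle. The monodromy group of $\Omega\setminus L$ is transitive on $p_0^{-1}(y)$, and it is generated by the transpositions attached to the meridians of $L$.

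Let $G_\pm$ be the monodromy groups of $\Sigma_\pm\setminus L$, and suppose that $G_+$ is not transitive. Then the transposition $\tau$ of some meridian interchanges two points in different $G_+$-orbits. Represent this meridian by an arc from $y$ to a small ball $B_0\subset\Omega$, centered on the axis of a winding chart, followed by the equator of $\partial B_0$. We take $\partial B_0$ to be flat near its poles and transverse to $z\partial_z+\frac12r\partial_r$. It is then level and convex, and is divided by its equator. We may take the arc to be embedded and Legendrian, with interior in $\Omega\setminus(L\cup B_0)$.

Join $B$ to $B_0$ by a contact $1$-handle along the arc. By (C3) we obtain a larger ball in $E$ with level convex boundary. Each of $\Sigma_\pm$ has been joined by a band to a hemisphere of $\partial B_0$. So the new monodromy groups are $\langle G_\pm,\tau\rangle$. The same argument applies to $G_-$ and to the new ball. After finitely many steps both groups are transitive, which proves the claim.

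Let $W=M\setminus p_0^{-1}(N\setminus B)$. This is a compact domain with connected boundary $p_0^{-1}(\Sigma)$. Since $M$ is connected, so is $W$. Theorem \ref{thm:extension} gives a winding map $W\to B$ that agrees with $p_0$ near $\partial W$. Together with $p_0$ on $M\setminus W$, it defines a winding map $p\colon M\to N$.

It remains to identify the homotopy class. We have $p=g$ on $M_0$ and $p(M_1)\subset N_1$. By Lemma \ref{lem:skeleton}(2), the maps $c\circ p$ and $c\circ g$ on $M_1$ are homotopic relative to $\partial M_1$. Since $c$ is a homotopy equivalence, the same holds for $p$ and $g$. Hence $p$ is homotopic to $g$ on $M$. The last assertion of the theorem is Lemma \ref{lem:qr}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:existence}]
A covering $N'\to N$ is a local isometry for the lifted subRiemannian structure, so we may replace $N$ by a finite covering. For (1), apply Theorem \ref{thm:A} to the lift of the map to the covering that corresponds to the image of $\pi_1(M)$.

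In (2) and (3) we may assume that $N$ is $\Sp^3$ or $\Sp^2\times\Sp^1$ and is co-oriented. There is always a map $M\to\Sp^3$ of degree $3$, which gives (2). For (3), take a primitive class $a\in H^1(M;\Z)$ and represent it by a map to $\Sp^1$. By Poincar\'e duality there is $b\in H^2(M;\Z)$ with $\langle b\cup a,[M]\rangle=\pm3$, with either sign. Since $\dim M=3$, the class $b$ is represented by a map to $\Sp^2\subset\mathbb{CP}^\infty$. With the right sign, the product map $M\to\Sp^2\times\Sp^1$ has degree $3$. It is surjective on fundamental groups because $a$ is primitive.
\end{proof}

\section{Heisenberg ellipticity}\label{sec:elliptic}

We write $\He=\R^3$ with the product
\[
(x_0,y_0,z_0)(x,y,z)=(x_0+x,\ y_0+y,\ z_0+z-x_0y)
\]
and the left-invariant contact form $\vartheta=dz+x\,dy$. Then $\vartheta\wedge d\vartheta=dx\wedge dy\wedge dz$. The existence part of Theorem \ref{thm:B} comes from Corollary \ref{cor:existence}. For the converse we need two obstructions that the growth of $\pi_1(N)$ does not detect.

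\begin{proposition}\label{prop:obstruction}
Let $(N,\eta)$ be closed, co-oriented and Heisenberg elliptic.
\begin{enumerate}
\item $N$ is not diffeomorphic to $\mathbb T^3$.
\item If $N=\Gamma\backslash\He$ as a smooth manifold, then $\eta$ and $\ker\vartheta$ define the same orientation.
\end{enumerate}
\end{proposition}

\subsection{Rescaling}

We adapt the rescaling method of \cite{BH,Pr}. On a contact $3$-manifold with contact form $\alpha$, the Rumin complex \cite{Rum} is
\[
\mathcal R^0\xrightarrow{\,d_H\,}\mathcal R^1\xrightarrow{\,d_R\,}\mathcal R^2\xrightarrow{\,d\,}\mathcal R^3 .
\]
Here $\mathcal R^0$ and $\mathcal R^3$ consist of the functions and the $3$-forms, $\mathcal R^1$ of the $1$-forms restricted to $\ker\alpha$, and $\mathcal R^2$ of the $2$-forms vanishing on $\ker\alpha$. One has $d_R\gamma=d\tilde\gamma$, where $\tilde\gamma$ is the unique extension of $\gamma$ with $d\tilde\gamma\in\mathcal R^2$. Every $2$-form lies in $\mathcal R^2$ after subtracting $d(k\alpha)$ for a suitable function $k$.

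Let $f\colon\He\to N$ be quasiregular, with $N$ as in Proposition \ref{prop:obstruction}. By \cite[Section 3]{GNWX}, $f$ is locally in the horizontal Sobolev class $W^{1,4}$ and has a Pansu differential $Df$ almost everywhere, and $\|Df\|^4$ is comparable to the Jacobian. Let $f^*$ denote the pull-back by $Df$. For $\omega$ in $\mathcal R^1$, $\mathcal R^2$, $\mathcal R^3$ we have $|f^*\omega|\le C\|Df\|^w$ with $w=1,3,4$, respectively. In Darboux charts, $f$ belongs to $W^{1,q}_{\rm loc}$ for some $q>4$ \cite{KMXa}. For such maps, $f^*$ commutes with the three differentials in the sense of distributions, by a theorem of Kleiner, M\"uller and Xie \cite{KMXb}. This statement is local, so it also applies to the lift of $f$ to the universal covering of $N$.

Fix a positive volume form $\omega_0$ on $N$ of total mass one, and regard $\nu=f^*\omega_0$ as a measure on $\He$. There are a constant $C_0$ and balls $B_j$ with
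\[
\nu(2B_j)\le C_0\,\nu(B_j),\qquad\nu(B_j)\to\nu(\He).
\]
If $\nu(\He)<\infty$, take $B_j=B(0,j)$. Otherwise we use Rickman's hunting argument. Choose $C_0$ so that every ball $2B$ is covered by $C_0$ balls of half the radius of $B$, centered in $2B$. Start with a ball of large measure. If it violates the inequality, one of the smaller balls has larger measure, and we pass to it. The process stops because $\nu$ is locally finite and has no atoms.

Let $f_j$ be $f$ composed with the similarity from $Q=B(0,2)$ onto $2B_j$, and put $\lambda_j=\nu(B_j)^{1/4}$. Then $\|Df_j\|/\lambda_j$ is bounded in $L^4(Q)$. We pass to subsequences without comment. The measures $\lambda_j^{-4}f_j^*\omega_0$ converge weakly on $Q$ to a measure $\mu\ne0$. Either $\lambda_j\to\infty$, or $\nu(\He)<\infty$ and $\mu$ is a point mass. In both cases H\"older's inequality gives $\int_Q\|Df_j\|^3=o(\lambda_j^4)$. Every $3$-form $\omega$ on $N$ equals $(\int_N\omega)\,\omega_0+d\sigma$ for some $\sigma\in\mathcal R^2$. Hence
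\begin{equation}\label{eq:equi}
\lambda_j^{-4}f_j^*\omega\to\Big(\int_N\omega\Big)\mu\quad\text{as distributions on }Q .
\end{equation}

Let $a$ be a closed $1$-form on $N$ and let $\sigma\in\mathcal R^2$ be closed. Write $f_j^*a=d_Hu_j$, where $u_j$ has mean zero on $Q$. By the Poincar\'e inequality and the compact Sobolev embedding on balls \cite{GN}, $u_j/\lambda_j\to u$ weakly in $W^{1,4}(Q)$ and strongly in $L^q(Q)$ for all $q<\infty$. Also $\lambda_j^{-3}f_j^*\sigma$ converges weakly in $L^{4/3}(Q)$ to a closed form $\bar\sigma$. For every test function $\varphi$ we have
\[
\int\varphi\,f_j^*(a\wedge\sigma)=-\int u_j\,d_H\varphi\wedge f_j^*\sigma .
\]
Divide by $\lambda_j^4$, pass to the limit using \eqref{eq:equi}, and integrate by parts again. This gives
\begin{equation}\label{eq:product}
d_Hu\wedge\bar\sigma=\Big(\int_Na\wedge\sigma\Big)\mu .
\end{equation}
If $b_1(N)>0$, the integral is non-zero for some $a$ and $\sigma$. In that case $\mu$ is absolutely continuous, and so $\lambda_j\to\infty$.

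\subsection{The obstructions}

\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
(1) On $\mathbb T^3$ there are closed $1$-forms $a_i$ and closed forms $\sigma_l\in\mathcal R^2$, $1\le i,l\le3$, with $\int a_i\wedge\sigma_l=\delta_{il}$. Evaluate \eqref{eq:product} at a typical point where $\mu$ has positive density. We obtain three linearly independent covectors on a horizontal plane, which is impossible.

(2) The closed forms $dx$ and $dy\wedge dz=dy\wedge\vartheta$ descend to $N$. Let $\alpha$ be a contact form for $\eta$, and choose $k$ so that $\sigma=dy\wedge dz-d(k\alpha)$ lies in $\mathcal R^2$ for $\eta$. With $N$ oriented by $\eta$, put
\[
c_0=\int_Ndx\wedge\sigma=\int_Ndx\wedge dy\wedge dz\ne0 .
\]
We have to show that $c_0>0$.

Lift $f_j$ to the universal covering $\R^3$. Compose it with a left translation so that its components $(u_j,v_j,w_j)$ have mean zero on $Q$. The forms $dx$, $dy$, $\vartheta$ are bounded on $N$. On the universal covering we have $\sigma=d_R(-z\,dy)$, and this remains true in the translated coordinates. Therefore
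\[
|d_Hu_j|+|d_Hv_j|+|d_Hw_j+u_j\,d_Hv_j|\le C\|Df_j\|,\qquad f_j^*\sigma=-d_R(w_j\,d_Hv_j).
\]
As above, $u_j/\lambda_j\to u$ and $v_j/\lambda_j\to v$. The functions $w_j/\lambda_j^2$ are bounded in $W^{1,3}(Q)$, so they converge in $L^2(Q)$ to some $w$. Since $\lambda_j\to\infty$, we get in the limit
\begin{equation}\label{eq:limit}
d_Hw=-u\,d_Hv,\qquad\bar\sigma=-d_R(w\,d_Hv),\qquad d_Hu\wedge\bar\sigma=c_0\,\mu .
\end{equation}

Choose a point $o$ at which $\mu$ has positive density and the third identity holds. We also require $o$ to be a Lebesgue point of $d_Hu,d_Hv\in L^4$ and of $\bar\sigma\in L^{4/3}$, written in left-invariant frames. Compose $(u,v,w)$ with the similarity from $B(0,1)$ onto $B(o,\rho)$. Apply a left translation in the target to make the means zero, and divide the components by $\rho$, $\rho$, $\rho^2$. The first two identities in \eqref{eq:limit} are preserved, with $\bar\sigma$ pulled back and divided by $\rho^3$.

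As $\rho\to0$, the first two components converge in $W^{1,4}$ to linear functions $u^0,v^0$ of $(x,y)$, with differentials $d_Hu(o)$ and $d_Hv(o)$. By the first identity, the third converges in $W^{1,3}$ to a function $w^0$ with $d_Hw^0=-u^0\,d_Hv^0$. The second identity becomes $\bar\sigma(o)=-d_R(w^0\,d_Hv^0)$, where $\bar\sigma(o)$ is regarded as a left-invariant form.

Write $du^0\wedge dv^0=\delta\,dx\wedge dy$. The form $\delta\vartheta-u^0dv^0$ is closed, and its primitives have the same horizontal differential as $w^0$. Hence it equals $dw^0$. So $d(w^0dv^0)=\delta\,\vartheta\wedge dv^0$ lies in $\mathcal R^2$, and $\bar\sigma(o)=\delta\,dv^0\wedge\vartheta$. It follows that
\[
(d_Hu\wedge\bar\sigma)(o)=\delta^2\,dx\wedge dy\wedge dz .
\]
By the third identity in \eqref{eq:limit}, $c_0\ge0$. Thus $c_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) Let $M$ be a nilmanifold with the contact structure $\ker\vartheta$. Since $b_1(M)=2$, Corollary \ref{cor:existence} gives a quasiregular mapping $M\to(N,\eta)$. Compose it with the covering $\He\to M$.

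(2) By \cite{FLT}, $\pi_1(N)$ has polynomial growth, so it is virtually nilpotent by Gromov's theorem. By geometrization, $N$ is finitely covered by $\Sp^3$, $\Sp^2\times\Sp^1$, $\mathbb T^3$ or a manifold $\Gamma\backslash\He$; see \cite[Chapter 1]{AFW}. We may choose the covering so that the lift of $\eta$ is co-orientable. Since $\He$ is simply connected, the covering is Heisenberg elliptic too. Now apply Proposition \ref{prop:obstruction}.

For the last assertion, recall that a closed $3$-manifold is finitely covered by $\Sp^3$, $\Sp^2\times\Sp^1$ or a nilmanifold exactly when it has the geometry $\Sp^3$, $\Sp^2\times\R$ or $\mathrm{Nil}$, respectively. Every closed orientable $3$-manifold carries a contact structure, so (1) applies in the first two cases. The isometry group $\He\rtimes O(2)$ of $\mathrm{Nil}$ preserves the subRiemannian structure of $\He$. So in the third case there is a structure on $N$ for which the universal covering $\He\to N$ is a local isometry.
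\end{proof}

\subsection{Open questions}

Three parts of the existence problem are not settled here. The first concerns the degrees excluded from Theorem \ref{thm:A}. A winding map of degree one is a contactomorphism, but a quasiconformal map need not be smooth.

\begin{question}
Are quasiconformally homeomorphic closed contact $3$-manifolds contactomorphic? Which homotopy classes of primitive degree two contain a quasiregular mapping?
\end{question}

A map of positive degree between nilmanifolds has primitive degree one, so Theorem \ref{thm:A} gives no information about it.

\begin{question}
Is every Heisenberg elliptic contact structure on a nilmanifold contactomorphic to $\ker\vartheta$?
\end{question}

Finally, the facts (S1)--(S3) restrict our method to dimension three.

\begin{question}
Does every closed co-oriented contact manifold of dimension at least five admit a quasiregular mapping onto the standard contact sphere?
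\end{question}

\begin{thebibliography}{GNWX}

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem[Av]{Av} R. Avdek, \emph{Liouville hypersurfaces and connect sum cobordisms}, J. Symplectic Geom. 19 (2021); arXiv:1204.3145.

\bibitem[BO]{BO} K. L. Baker and S. Onaran, \emph{Non-looseness of boundaries of Legendrian ribbons}, arXiv:2307.06828.

\bibitem[BE78]{BE78} I. Berstein and A. L. Edmonds, \emph{The degree and branch set of a branched covering}, Invent. Math. 45 (1978).

\bibitem[BE79]{BE79} I. Berstein and A. L. Edmonds, \emph{On the construction of branched coverings of low-dimensional manifolds}, Trans. Amer. Math. Soc. 247 (1979).

\bibitem[BH]{BH} M. Bonk and J. Heinonen, \emph{Quasiregular mappings and cohomology}, Acta Math. 186 (2001).

\bibitem[CE]{CE} R. Casals and J. B. Etnyre, \emph{Transverse universal links}, arXiv:1712.09968.

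\bibitem[Ca]{Ca} M. Casey, \emph{Branched covers of contact manifolds}, Ph.D. thesis, Georgia Institute of Technology, 2013.

\bibitem[Ed]{Ed} A. L. Edmonds, \emph{Deformation of maps to branched coverings in dimension three}, Math. Ann. 245 (1979).

\bibitem[El]{El} Y. Eliashberg, \emph{Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem[Et]{Et} J. B. Etnyre, \emph{Lectures on open book decompositions and contact structures}, Clay Math. Proc. 5 (2006).

\bibitem[FLP]{FLP} K. F\"assler, A. Lukyanenko and K. Peltonen, \emph{Quasiregular mappings on sub-Riemannian manifolds}, J. Geom. Anal. 26 (2016).

\bibitem[FLT]{FLT} K. F\"assler, A. Lukyanenko and J. T. Tyson, \emph{Heisenberg quasiregular ellipticity}, Rev. Mat. Iberoam. 35 (2019); arXiv:1610.07665.

\bibitem[GN]{GN} N. Garofalo and D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996).

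\bibitem[Ge]{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[Gi91]{Gi91} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem[Gi02]{Gi02} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol. II.

\bibitem[Go]{Go} J. Gonzalo, \emph{Branched covers and contact structures}, Proc. Amer. Math. Soc. 101 (1987).

\bibitem[GNWX]{GNWX} C.-Y. Guo, S. Nicolussi Golo, M. Williams and Y. Xuan, \emph{Quasiregular mappings between equiregular subRiemannian manifolds}, arXiv preprint, first version 2015.

\bibitem[HH]{HH} J. Heinonen and I. Holopainen, \emph{Quasiregular maps on Carnot groups}, J. Geom. Anal. 7 (1997).

\bibitem[Hi]{Hi} H. M. Hilden, \emph{Three-fold branched coverings of $S^3$}, Amer. J. Math. 98 (1976).

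\bibitem[Ho]{Ho} K. Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).

\bibitem[HKM]{HKM} K. Honda, W. H. Kazez and G. Mati\'c, \emph{The contact invariant in sutured Floer homology}, Invent. Math. 176 (2009).

\bibitem[Jo]{Jo} J. Jormakka, \emph{The existence of quasiregular mappings from $\R^3$ to closed orientable 3-manifolds}, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes 69 (1988).

\bibitem[KMXa]{KMXa} B. Kleiner, S. M\"uller and X. Xie, \emph{Pansu pullback and exterior differentiation for Sobolev maps on Carnot groups}, arXiv:2007.06694.

\bibitem[KMXb]{KMXb} B. Kleiner, S. M\"uller and X. Xie, \emph{Sobolev mappings and the Rumin complex}, arXiv:2101.04528.

\bibitem[Kl]{Kl} P. Kluitmann, \emph{Hurwitz action and finite quotients of braid groups}, Contemp. Math. 78 (1988).

\bibitem[MM]{MM} J. M. Montesinos-Amilibia and H. R. Morton, \emph{Fibred links from closed braids}, Proc. London Math. Soc. 62 (1991).

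\bibitem[MP]{MP} M. Mulazzani and R. Piergallini, \emph{Lifting braids}, Rend. Istit. Mat. Univ. Trieste 32, Suppl. 1 (2001).

\bibitem[Oz]{Oz} B. Ozbagci, \emph{Contact handle decompositions}, Topology Appl. 158 (2011).

\bibitem[Pr]{Pr} E. Prywes, \emph{A bound on the cohomology of quasiregularly elliptic manifolds}, Ann. of Math. 189 (2019).

\bibitem[RV]{RV} J. Rodr\'iguez-Viorato, \emph{The existence of a transverse universal knot}, arXiv:2001.03663.

\bibitem[Ru]{Ru} L. Rudolph, \emph{Constructions of quasipositive knots and links I}, Monogr. Enseign. Math. 31 (1983).

\bibitem[Rum]{Rum} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994).

\bibitem[St]{St} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983).

\end{thebibliography}

\end{document}
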